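\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gr}{\mathrm{Gr}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Compact complex manifolds with the integral cohomology of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

How much topological information is needed to recognize the projective space $\PP^n$ among compact complex manifolds?

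The classical answer assumes a K\"ahler metric. By work of Hirzebruch-Kodaira \cite{HK} and Yau \cite{Yau}, a compact K\"ahler manifold homeomorphic to $\PP^n$ is biholomorphic to it. For odd $n$ the proof uses only the cohomology ring and the Pontryagin classes. The Riemann-Roch theorem shows that the positive generator $H$ of the Picard group has $\chi(H)=n+1$, and Kodaira vanishing then produces $n+1$ sections, which serve as homogeneous coordinates. It is natural to ask whether the ring alone is enough:
\begin{itemize}
\item Is a compact complex manifold with the integral cohomology ring of $\PP^n$ biholomorphic to $\PP^n$?
\end{itemize}
This problem is the subject of Debarre's survey \cite{Deb}. The answer is yes for $n\leq 2$, since fake projective planes have non-zero first homology \cite{Yau,PY}. In the K\"ahler case, work of Fujita \cite{Fuj} and Libgober-Wood \cite{LW} leaves no exceptions for $n\leq 6$, apart from hypothetical ball quotients of even dimension. For $n=3$, a counterexample follows from the complex structure on $S^6$ announced in 2026 (see \cite{Chen} and its references). Blowing up a point of that manifold gives a threefold diffeomorphic to $\PP^3$, with $c_1^3=-8$ in place of $64$. We know of no earlier counterexample with $n\geq 4$, and of none in any dimension that has the Chern classes of $\PP^n$.

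We show that the answer is negative in infinitely many dimensions, even when the Chern classes are prescribed.

\begin{bigthm}\label{thm:main}
There is an even integer $N>4$ such that, for every positive $n\equiv -1 \pmod N$, there are infinitely many pairwise non-homotopy-equivalent compact complex manifolds $X$ of dimension $n$ with the following properties:
\begin{enumerate}
\item $H^*(X,\Z)\simeq \Z[h]/(h^{n+1})$, where $h$ has degree two and $\langle h^n,[X]\rangle=1$.
\item The total Chern class of $X$ is $(1+h)^{n+1}$.
\item The group $\pi_1X$ is infinite, and $X$ admits no K\"ahler metric.
\end{enumerate}
\end{bigthm}

These manifolds are quotients $\W=\Gamma\backslash\Omega$, where $\Omega$ is the complement of the limit set $\Lambda$ of an Anosov representation in a flag variety. Such domains were constructed by Guichard-Wienhard \cite{GW} and Kapovich-Leeb-Porti \cite{KLP1}, and they generalize the Schottky coverings of Nori \cite{Nori} and L\'arusson \cite{Lar}.

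Our method comes from Dumas-Sanders \cite{DS}, who show that $\W$ inherits its invariants from the flag variety because $\Lambda$ is a thin family of Schubert varieties over the boundary of $\Gamma$. They compute the homology of $\W$ for surface groups by applying Alexander duality to this family. They compute sheaf cohomology by bounding the Hausdorff dimension of $\Lambda$ and extending across it. In both calculations, $\W$ differs from the flag variety through the cohomology of $\Gamma$. We apply these ideas to an \emph{acyclic} group, meaning one with the integral homology of a point.

\begin{bigthm}\label{thm:topology}
Let $\Gamma$ be an infinite, torsion-free, acyclic hyperbolic group and $G$ a connected complex semisimple Lie group. Let $\rho:\Gamma\to G$ be $P_A$-Anosov, and let $\W$ be the quotient of the domain in $G/P_D$ defined by a balanced ideal of type $(P_A,P_D)$. Then there is an isomorphism of graded rings
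\[ H^*(G/P_D,\Z)\simeq H^*(\W,\Z) \]
which preserves Chern classes and evaluation on the fundamental class.
\end{bigthm}

To apply this to projective space we need an acyclic group with a representation that is Anosov in the middle dimension. We build one from a complex of $28$ hexagons.

\begin{bigthm}\label{thm:group}
There are an infinite, torsion-free, acyclic hyperbolic group $\Gamma$ and an even integer $N>4$ such that, for every $m\geq1$, the free product $\Gamma_m$ of $m$ copies of $\Gamma$ has a representation in $\SL_N\C$ that is Anosov for the stabilizer of an $(N/2)$-plane.
\end{bigthm}

The sum of $r$ copies of this representation gives a manifold $X_{m,r}$ of dimension $n=Nr-1$. As $r$ grows, the codimension of the limit set grows too, and many holomorphic invariants of $X_{m,r}$ agree with those of $\PP^n$.

\begin{bigthm}\label{thm:complex}
Put $C=N^2/4+1$, and let $X=X_{m,r}$ have dimension $n\geq 2C+5$. Then:
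\begin{enumerate}
\item $\pi_1X\simeq\Gamma_m$.
\item $h^{p,q}(X)=h^{p,q}(\PP^n)$ whenever $|q-n/2|>C$.
\item $\mathrm{Pic}(X)\simeq\Z$ is generated by a line bundle $H$ with $c_1(H)=h$, and $\chi(X,H^d)=\binom{n+d}{n}$ for $d\geq0$.
\item $H^0(X,H)=0$, while $\dim H^2(X,H)-\dim H^1(X,H)=n+1$.
\end{enumerate}
\end{bigthm}

Part (iv) shows where the Hirzebruch-Kodaira argument fails. The classes predicted by Riemann-Roch are present, but they lie in degree two.

\subsection{The role of the dimension and the fundamental group}

The integer $N$ involves the index of a subgroup supplied by a separability theorem, and we have not computed it. Our construction gives no homology projective spaces of even dimension. It also depends on having an infinite fundamental group. Thus we do not decide whether the smooth manifold $\PP^n$ has exotic complex structures for $n\geq4$, and the K\"ahler case of the question remains untouched. Finally, we do not determine the Hodge numbers in the band excluded from Theorem~\ref{thm:complex}(ii).

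\subsection{An illustrative example}

The mechanism is easiest to see in a model that we cannot realize. Suppose that a non-trivial convex cocompact group $\Gamma$ of isometries of $\HH^5$ were torsion-free and acyclic. The conformal boundary of $\Gamma\backslash\HH^5$ would be a homology $4$-sphere. Its twistor space would be the quotient of a domain in $\PP^3$, as in \cite{SV}, and would have the cohomology of $\PP^3$.

Theorem~\ref{thm:topology} replaces the sphere bundle in this picture by a duality argument, so that any representation with a gap in the middle dimension can be used. Such a representation can be induced from a subgroup of finite index. It is therefore enough to find an acyclic group that is \emph{virtually} convex cocompact in some real hyperbolic space.

\subsection{Outline}

Section~\ref{sec:anosov} recalls the domains we use, and Section~\ref{sec:topology} proves Theorem~\ref{thm:topology}. Section~\ref{sec:lattice} constructs the acyclic group. Section~\ref{sec:reps} constructs its representations and proves Theorems~\ref{thm:group} and~\ref{thm:main}. Section~\ref{sec:complex} proves Theorem~\ref{thm:complex}, and Section~\ref{sec:complements} gives the corresponding examples for quadrics.

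\section{Anosov representations and domains}\label{sec:anosov}

\subsection{Limit sets in flag varieties}

Let $\Gamma$ be an infinite, torsion-free hyperbolic group. Let $G$ be a connected complex semisimple group with parabolic subgroups $P_A$ and $P_D$, where $P_A$ is conjugate to its opposite. A $P_A$-Anosov representation $\rho:\Gamma\to G$ has a continuous equivariant limit map $\xi:\partial\Gamma\to G/P_A$.

A balanced ideal of type $(P_A,P_D)$ in the Weyl group determines a $P_A$-invariant union of Schubert varieties $\Phi\subset G/P_D$. For $t\in\partial\Gamma$ with $\xi(t)=gP_A$, put $\Lambda_t=g\Phi$. The \emph{limit set} is $\Lambda=\bigcup_t\Lambda_t$, and the \emph{domain} is its complement $\Omega$.

\begin{thm}[{\cite{KLP1}; see also \cite[Section~3]{DS}}]\label{thm:klp}
The set $\Lambda$ is compact, the sets $\Lambda_t$ are the fibers of a continuous equivariant map $\Lambda\to\partial\Gamma$, and $\Gamma$ acts properly discontinuously and cocompactly on $\Omega$.
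\end{thm}

The action on $\Omega$ is free because $\Gamma$ is torsion-free, so $\W=\Gamma\backslash\Omega$ is a compact complex manifold. The set $\Phi$ is a subcomplex of the Schubert decomposition, all of whose cells have even dimension. Hence $H^*(\Phi,\Z)$ is free and $H^*(G/P_D,\Z)\to H^*(\Phi,\Z)$ is surjective.

\subsection{Half-expanding representations}

Let $V$ be a Hermitian vector space of dimension $2k$, and write $\sigma_1\geq\dots\geq\sigma_{2k}$ for singular values. Call a representation $\rho:\Gamma\to\mathrm{GL}(V)$ of a finitely generated group \emph{half-expanding} if there are $a,b>0$ with
\[ \sigma_k(\rho(\gamma))\geq e^{a|\gamma|-b},\qquad \sigma_{k+1}(\rho(\gamma))\leq e^{-a|\gamma|+b} \]
for all $\gamma\in\Gamma$, where $|\gamma|$ is word length. This property is preserved by direct sums, by duals, and by restriction to undistorted subgroups. It holds for $\rho$ as soon as it holds on a subgroup of finite index.

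Exponential growth of $\sigma_k/\sigma_{k+1}$ characterizes the representations in $\SL(V)$ that are Anosov for the stabilizer of a $k$-plane \cite{KLP2,BPS}. The limit map takes values in $\Gr_k(V)$. If $\gamma_i\to t$, then $\xi(t)$ is the limit of the span of the $k$ longest axes of the image of the unit ball under $\rho(\gamma_i)$. For half-expanding representations, it follows that the limit map of a direct sum is the sum of the limit maps. Likewise, the limit map of the dual is the annihilator of $\xi$.

The Schubert varieties of $\PP(V)$ form a chain of $2k$ linear subspaces, and the lower half of the chain defines a balanced ideal. Theorem~\ref{thm:klp} therefore applies with
\begin{equation}\label{eq:limit}
\Lambda_t=\PP(\xi(t))\subset\PP(V).
\end{equation}

\section{Topology}\label{sec:topology}

Coefficients in this section are integers, and $H_c^*$ denotes sheaf cohomology with compact supports. We prove a slightly more general form of Theorem~\ref{thm:topology}.

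\begin{prop}\label{prop:top}
Let a connected Lie group $G$ act holomorphically on a compact connected complex manifold $Y$ with $\chi(Y)\neq0$. Let $\Gamma$ be an infinite, torsion-free, acyclic hyperbolic group acting on $Y$ through $G$. Suppose that $\Lambda\subset Y$ is a compact invariant set such that:
\begin{enumerate}
\item $\Gamma$ acts freely, properly discontinuously and cocompactly on $\Omega=Y-\Lambda$.
\item There is a continuous equivariant map $\Lambda\to\partial\Gamma$ whose fibers are $G$-translates of one compact analytic subset $\Phi$.
\item $H^*(\Phi)$ is free and $H^*(Y)\to H^*(\Phi)$ is surjective.
\end{enumerate}
Put $\W=\Gamma\backslash\Omega$. Then there is a graded ring isomorphism $\theta:H^*(Y)\to H^*(\W)$ preserving evaluation on the fundamental class. It sends the Chern classes of each $G$-equivariant vector bundle to those of its descent to $\W$.
\end{prop}

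\subsection{The bundle of boundaries}

By Bestvina-Mess \cite{BM}, there is a finite simplicial classifying complex $K$ for $\Gamma$ such that $\overline K=\widetilde K\cup\partial\Gamma$ is a compact contractible $\Gamma$-space. Embed $K$ in some $\R^s$. Let $M$ be an open regular neighborhood of $K$, with deformation retraction $r:M\to K$. For a $\Gamma$-space $Z$, write
\[ Z_M=\Gamma\backslash(\widetilde M\times Z). \]
The next lemma is a cohomological form of the Gysin sequence of Emerson-Meyer \cite{EM}.

\begin{lem}\label{lem:gysin}
We have $H_c^*((\partial\Gamma)_M)=0$.
\end{lem}

\begin{proof}
The set $(\partial\Gamma)_M$ is closed in $\overline K_M$, with complement $\widetilde K_M$. By the long exact sequence, it suffices to show that the map
\begin{equation}\label{eq:gysin}
H_c^*(\widetilde K_M)\to H_c^*(\overline K_M)
\end{equation}
is an isomorphism.

The projection $\pi:\overline K_M\to M$ is proper with contractible fibers, so $\pi^*$ is an isomorphism on $H_c^*$. Since $M$ is an oriented acyclic $s$-manifold, Poincar\'e duality shows that the target of \eqref{eq:gysin} is $\Z$, concentrated in degree $s$.

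The other projection $\widetilde K_M\to K$ is a bundle whose fiber is the contractible manifold $\widetilde M$, and its monodromy preserves orientation. Thus $H_c^j(\widetilde K_M)\simeq H^{j-s}(K)$. So the source of \eqref{eq:gysin} is also $\Z$ in degree $s$. It is generated by any class that restricts to the orientation class of a fiber.

Consider the compact set $\Delta=\{[x,x]:x\in\widetilde K\}\subset\widetilde K_M$. The covering $\widetilde K_M\to M\times K$ identifies a neighborhood of $\Delta$ with a neighborhood of the diagonal. There the map $(y,x)\mapsto y-x\in\R^s$ vanishes exactly on $\Delta$. Pulling back the generator of $H^s(\R^s,\R^s-0)$ gives a class $u$ supported on $\Delta$. It restricts to the orientation class of each fiber, so it generates $H_c^s(\widetilde K_M)$.

Let $\tilde r$ be the lift of $r$ that fixes $\widetilde K$. The map $\zeta(y)=[\tilde y,\tilde r(\tilde y)]$ is a proper section of $\pi$, so $\zeta^*$ is inverse to $\pi^*$. We have $\zeta^{-1}(\Delta)=K$, and $\zeta^*u$ is the pullback of the generator under $y\mapsto y-r(y)$. Its value in $H_c^s(M)=\Z$ is therefore the fixed point index of $r:M\to M$. By the Lefschetz-Hopf theorem \cite[Section~VII.6]{Dold}, this index equals the Lefschetz number of $r|_K$, which is $\chi(K)=1$. Hence \eqref{eq:gysin} is an isomorphism.
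\end{proof}

\subsection{Cohomology of quotient manifolds}

\begin{proof}[Proof of Proposition~\ref{prop:top}]
Consider the maps
\[ \W\longleftarrow\Omega_M\longrightarrow Y_M\longleftarrow Y. \]
The first is a bundle with contractible fiber $\widetilde M$, so it is a homotopy equivalence. The last is the inclusion of a fiber of $Y_M\to M$. Since $G$ is connected, $\Gamma$ acts trivially on $H_*(Y)$. Since $M$ is acyclic, the Serre spectral sequence then shows that this inclusion is a homology equivalence.

We claim that the middle map is also a homology equivalence. Let $n=\dim_\C Y$. The set $\Lambda_M$ is closed in the oriented manifold $Y_M$, so Alexander duality gives
\[ H_j(Y_M,\Omega_M)\simeq H_c^{s+2n-j}(\Lambda_M). \]

Let $p:\Lambda_M\to(\partial\Gamma)_M$ be the proper map given by (ii). The stalks of $R^bp_*\Z$ are the groups $H^b(g\Phi)$. Restriction of global classes maps the constant sheaf $H^b(Y_M)\simeq H^b(Y)$ to $R^bp_*\Z$. This map is surjective on stalks by (iii). Its kernel is the same at every point, because all translates of $\Phi$ are homotopic in $Y$. Therefore $R^bp_*\Z$ is the constant sheaf with free stalk $H^b(\Phi)$.

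By Lemma~\ref{lem:gysin}, every term $H_c^a((\partial\Gamma)_M,R^bp_*\Z)$ of the Leray spectral sequence vanishes. Thus $H_c^*(\Lambda_M)=0$, which proves the claim.

The three maps now induce a ring isomorphism $\theta$. A $G$-equivariant bundle $E$ on $Y$ gives a bundle $E_M$ on $Y_M$. It restricts to $E$ on $Y$, and on $\Omega_M$ it is the pullback of the descent of $E$. This proves the assertion about Chern classes, and in particular $\theta(c(Y))=c(\W)$.

Finally, $\theta$ preserves evaluation on the fundamental class up to a sign. Evaluating the top Chern class gives $\chi(\W)=\pm\chi(Y)$ with that sign. The two manifolds have the same Betti numbers and $\chi(Y)\neq0$, so the sign is positive.
\end{proof}

Theorem~\ref{thm:topology} follows, since Theorem~\ref{thm:klp} and the paragraph after it verify the hypotheses for $Y=G/P_D$.

\section{An acyclic lattice}\label{sec:lattice}

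\subsection{A complex of hexagons}

Let $\Xi=\{1,\dots,4\}\times\{1,\dots,7\}$, viewed as a grid with row coordinate $\mathsf r$ and column coordinate $\mathsf c$. We write $ab$ for the cell $(a,b)$. Define four permutations of $\Xi$ by their cycles:
\begin{align*}
\alpha&=(21\ 31)(14\ 34)(15\ 45), & \beta&=(41\ 42\ 44\ 46)(13\ 16\ 17)(35\ 37),\\
\alpha'&=(22\ 42)(16\ 46)(17\ 37), & \beta'&=(31\ 32\ 34\ 36)(13\ 14\ 15)(45\ 47).
\end{align*}
The permutations $\alpha,\alpha'$ preserve each column, and $\beta,\beta'$ preserve each row. The supports of $\alpha$ and $\beta$ are disjoint, as are those of $\alpha'$ and $\beta'$. Define functions on $\Xi$, indexed by $\Z/6$, by
\[ f_1=\mathsf r,\quad f_2=\mathsf c\beta,\quad f_3=\mathsf r\alpha,\quad f_4=\mathsf c,\quad f_5=\mathsf r\alpha',\quad f_6=\mathsf c\beta'. \]
Each pair of consecutive functions is a bijection from $\Xi$ to $\Xi$, because
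\begin{equation}\label{eq:pairs}
\begin{aligned}
(f_1,f_2)&=\beta, & (f_3,f_2)&=\alpha\beta, & (f_3,f_4)&=\alpha,\\
(f_5,f_4)&=\alpha', & (f_5,f_6)&=\alpha'\beta', & (f_1,f_6)&=\beta'.
\end{aligned}
\end{equation}

We form a $2$-complex $L$ with vertices $v_i$, $i\in\Z/6$. For each value $a$ of $f_i$, there is an edge $e_{i,a}$ of \emph{type} $i$ from $v_i$ to $v_{i+1}$. For each $x\in\Xi$, there is a hexagon with boundary $e_{1,f_1(x)}\cdots e_{6,f_6(x)}$. Thus
\[ \chi(L)=6-(3\cdot4+3\cdot7)+28=1. \]
An edge of type $i$ lies in $q_i$ hexagons, where $q_i=7$ for odd $i$ and $q_i=4$ for even $i$.

By \eqref{eq:pairs}, each vertex link is the complete bipartite graph $K_{4,7}$. Give each face the metric of a regular right-angled hyperbolic hexagon. The links then have girth $2\pi$, so $L$ is locally $\mathrm{CAT}(-1)$ \cite[Chapter~II.5]{BH}. Hence $L$ is aspherical and $\Gamma=\pi_1L$ is torsion-free and hyperbolic.

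Let $\Theta_i$ be the union of the edges of type $i$. Distinct edges of the same type make an angle $\pi$ at a vertex, so $\Theta_i$ is locally convex. Its fundamental group is therefore a quasiconvex free subgroup of $\Gamma$. In particular, $\Gamma$ is infinite.

\begin{prop}\label{prop:acyclic}
The complex $L$ is acyclic.
\end{prop}

\begin{proof}
Since $L$ is finite and connected with $\chi(L)=1$, it suffices to show that $H_2(L,F)=0$ for every field $F$. A $2$-cycle is a function $\varphi:\Xi\to F$ whose sum over each fiber of each $f_i$ is zero. In particular, its row and column sums vanish.

We first show that $\varphi$ is invariant under $\beta$. The function $\psi=\varphi\circ\beta^{-1}-\varphi$ vanishes outside the support of $\beta$ and has sum zero on each cycle of $\beta$. The conditions for $f_2$ and $f_4$ show that it has sum zero on each column.

Regard each cell in the support of $\beta$ as an edge joining its cycle to its column. The three cycles meet the columns $\{1,2,4,6\}$, $\{3,6,7\}$ and $\{5,7\}$, so the resulting graph is a tree. A function on the edges of a finite tree with sum zero at every vertex vanishes, as one sees by removing leaves. Thus $\psi=0$.

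The same argument applies to $\beta'$, whose cycles meet the columns $\{1,2,4,6\}$, $\{3,4,5\}$ and $\{5,7\}$. With rows in place of columns, it applies to $\alpha$ and $\alpha'$. The sets of rows are $\{2,3\},\{1,3\},\{1,4\}$ for $\alpha$, and $\{2,4\},\{1,4\},\{1,3\}$ for $\alpha'$.

The orbit of the cell $13$ under $\langle\beta,\alpha'\rangle$ and its orbit under $\langle\beta',\alpha\rangle$ are, respectively,
\[ \{13,16,17,22,35,37,41,42,44,46\},\qquad \{13,14,15,21,31,32,34,36,45,47\}. \]
So $\varphi$ takes a single value $z$ on these $19$ cells, and it has the form
\[
\begin{pmatrix}
x_1&x_2&z&z&z&z&z\\
z&z&y_3&y_4&y_5&y_6&y_7\\
z&z&w_1&z&z&z&z\\
z&z&w_2&z&z&z&z
\end{pmatrix}.
\]
The first two columns give $x_1=x_2=-3z$. The first row then gives $-z=0$. The last four columns give $y_4=\dots=y_7=0$, and the last three rows give $y_3=w_1=w_2=0$.
\end{proof}

\subsection{Comparison with a graph product}

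Consider the graph product
\[ \Pi=\langle s_i,\ i\in\Z/6 \mid s_i^{q_i}=1,\ s_is_{i+1}=s_{i+1}s_i\rangle, \]
and put $A_i=\langle s_i\rangle$. Let $\mathcal B$ be the complex whose hexagons are the elements of $\Pi$, whose edges are the cosets $gA_i$, and whose vertices are the cosets $gA_iA_{i+1}$. It is the universal development of a hexagon of finite groups, and so it is simply connected \cite[Chapter~II.12]{BH}.

The following is a case of Haglund's commensurability theorem for right-angled buildings \cite{Hag}. We recall the argument.

\begin{prop}\label{prop:comm}
Some normal subgroup $\Gamma_0<\Gamma$ of finite index is isomorphic to a subgroup of finite index in $\Pi$.
\end{prop}

\begin{proof}
Dividing each hexagon into six squares makes $L$ a non-positively curved square complex. A hyperbolic fundamental group of a compact non-positively curved cube complex has separable quasiconvex subgroups \cite{Agol,HW}. So this is true of $\Gamma$.

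Define a graph $\widehat\Theta_i$ with one vertex for each edge of $L$ of type $i\pm1$. Each hexagon contributes one edge, which joins its sides of types $i-1$ and $i+1$. Since the links of $L$ are complete bipartite, sending each hexagon to its side of type $i$ defines a covering $\widehat\Theta_i\to\Theta_i$ of degree $q_i$.

The kernel $N_i$ of its monodromy has finite index in $\pi_1\Theta_i$, so it is quasiconvex in $\Gamma$. By separability, some subgroup of finite index in $\Gamma$ meets $\pi_1\Theta_i$ exactly in $N_i$. Choose a normal subgroup $\Gamma_0$ of finite index contained in all six of these subgroups, and let $L_0\to L$ be the corresponding cover.

The covering $\widehat\Theta_i$ becomes trivial over each component of the preimage of $\Theta_i$ in $L_0$. Number its sheets there by $\Z/q_i$. Each hexagon $x$ of $L_0$ then receives a label $\ell_i(x)\in\Z/q_i$. The hexagons around an edge of type $i$ take each value of $\ell_i$ once, and hexagons sharing an edge of type $i\pm1$ have the same value of $\ell_i$.

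Define $x\cdot s_i$ to be the hexagon that shares the side of type $i$ with $x$ and has label $\ell_i(x)+1$. At a vertex between sides of types $i$ and $i+1$, the labels $(\ell_i,\ell_{i+1})$ identify the incident hexagons with $\Z/q_i\times\Z/q_{i+1}$. The operations $s_i$ and $s_{i+1}$ act there as the two coordinate translations.

We obtain a right action of $\Pi$ on the hexagons, which is transitive because $L_0$ and its links are connected. Each $A_iA_{i+1}$ acts freely. The edges and vertices of $L_0$ correspond to the orbits of the groups $A_i$ and $A_iA_{i+1}$. Thus $L_0$ is the quotient of $\mathcal B$ by the stabilizer of a hexagon of $L_0$, and this stabilizer acts freely on $\mathcal B$. It is therefore isomorphic to $\Gamma_0$.
\end{proof}

\section{Representations}\label{sec:reps}

\subsection{An action on hyperbolic space}

Convex cocompact actions of such graph products on real hyperbolic spaces were constructed by Bourdon \cite{Bou} and, for even-sided polygons of finite groups, by Kapovich \cite{Kap}. The case we need has a short direct proof.

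\begin{prop}\label{prop:cc}
The group $\Pi$ acts isometrically on $\HH^{23}$ with quasi-isometrically embedded orbits.
\end{prop}

\begin{proof}
Let $\nu_i\in\R^{2,1}$ be the inward unit normals of a regular right-angled hexagon with center $o\in\HH^2$. Then
\[ \langle\nu_i,\nu_{i\pm1}\rangle=0,\quad \langle\nu_i,\nu_{i\pm2}\rangle=-2,\quad \langle\nu_i,\nu_{i+3}\rangle=-3,\quad \langle o,\nu_i\rangle=1. \]
Form the orthogonal sum $\R^{2,1}\oplus\bigoplus_iU_i'\simeq\R^{23,1}$, where $U_i'$ is Euclidean of dimension $q_i-2$. In $U_i=\R\nu_i\oplus U_i'$, choose a regular simplex centered at the origin with $\nu_i$ as a vertex. Let $s_i$ permute its $q_i$ vertices cyclically and act trivially on $U_i^\perp$. Since $U_i\perp U_{i+1}$, this defines an action of $\Pi$ on $\HH^{23}$.

Put $\lambda_i=q_i/(q_i-1)>1$. For $1\neq a\in A_i$, the vector $w_a=a\nu_i-\nu_i$ lies in $-\lambda_i\nu_i+U_i'$ and satisfies $\langle w_a,w_a\rangle=2\lambda_i$. Define
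\[ B_i=\bigcup_{1\neq a\in A_i}\{x\in\HH^{23}:\langle x,w_a\rangle\geq0\},\qquad D_i=\HH^{23}-B_i. \]
Then $o\in D_i$, and $aD_i\subset B_i$ for $1\neq a\in A_i$. The groups $A_{i\pm1}$ fix $U_i$ pointwise, so they preserve $B_i$ and $D_i$.

If $j\neq i,i\pm1$ and $a\in A_i$, $b\in A_j$ are non-trivial, then
\[ \frac{\langle w_a,w_b\rangle}{|w_a||w_b|}=\frac{\sqrt{\lambda_i\lambda_j}}{2}\langle\nu_i,\nu_j\rangle\leq-\sqrt{\lambda_i\lambda_j}<-1. \]
The corresponding half-spaces both omit $o$, so they are disjoint and at positive distance. Hence there is $\varepsilon>0$ with
\begin{equation}\label{eq:apart}
d(B_i,B_j)\geq\varepsilon\qquad\text{for } j\neq i,i\pm1.
\end{equation}

Consider words $a_1\cdots a_l$ whose syllables are non-trivial elements of the groups $A_i$. A \emph{shuffle} is a sequence of interchanges of consecutive syllables of adjacent types. Call a word \emph{reduced} if no shuffle makes two syllables of the same type consecutive. A word of minimal length for a given element is reduced.

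We claim that if $g$ is a reduced word in which no syllable of type $i$ can be shuffled to the front, then $go\in D_i$. This is clear for the empty word. Otherwise write $g=ag'$ with $a\in A_j$, so that $j\neq i$, and use induction on the length.
\begin{itemize}
\item If $j=i\pm1$, then $g'o\in D_i$, and $a$ preserves $D_i$.
\item If $j\neq i\pm1$, then $g'o\in D_j$ because $g$ is reduced. Hence $go\in B_j\subset D_i$.
\end{itemize}

Now let $g=a_1\cdots a_l$ be reduced. To the syllable $a_t$, of type $i$, attach the region $R_t=a_1\cdots a_{t-1}B_i$. Shuffles do not change the region attached to a syllable. Applying the claim to $a_{t-1}^{-1}\cdots a_1^{-1}$ and to $a_{t+1}\cdots a_l$ gives $o\notin R_t$ and $go\in R_t$.

Order the syllables by the transitive closure of the relation ``occurs earlier and has non-adjacent type'', where equal types count as non-adjacent. The shuffles of the word are the linear extensions of this partial order. An antichain has pairwise adjacent types, so it has at most two elements. Therefore there is a maximal chain with at least $l/2$ elements.

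Two successive members $a\in A_i$ and $b\in A_j$ of this chain can be made consecutive by a shuffle. Their types are non-adjacent, and they are distinct because the word is reduced. Their regions thus have the form $uB_i$ and $uaB_j$. By \eqref{eq:apart}, the open $\varepsilon$-neighborhood of $uaB_j$ lies in $uaD_i\subset uB_i$. Going along the chain gives
\[ d(o,go)\geq\varepsilon(l/2-1), \]
as required.
\end{proof}

\subsection{Spinors and induction}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
Let $\Gamma=\pi_1L$. It is infinite, torsion-free and hyperbolic, and it is acyclic by Proposition~\ref{prop:acyclic}. To treat all $m$ at once, we construct a half-expanding representation of $\Gamma^+=\Gamma*\langle t\rangle$, where $t$ has infinite order.

By Propositions~\ref{prop:comm} and~\ref{prop:cc}, the group $\Gamma_0$ is a convex cocompact group of isometries of $\HH^{23}$. Acting on $\HH^{24}$, it has non-empty domain of discontinuity. The kernel of the map $\Gamma^+\to\Gamma/\Gamma_0$ that kills $t$ is $\Gamma_0*F$, where $F$ is free of rank $d=[\Gamma:\Gamma_0]$.

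Choose $2d$ disjoint round balls in the interior of a fundamental domain for $\Gamma_0$ at infinity, and pair them by Schottky generators. By Klein's combination theorem \cite[Chapter~VII]{Mas}, this gives a discrete faithful action of $\Gamma_0*F$ on $\HH^{24}$. The action is convex cocompact, because its quotient manifold with boundary is obtained from that of $\Gamma_0$ by attaching $d$ one-handles.

Pass to the orientation-preserving subgroup. Its preimage in $\mathrm{Spin}(24,1)$ is finitely generated and linear, hence residually finite, so it has a subgroup of finite index not containing $-1$. We obtain a normal subgroup $\Gamma'<\Gamma^+$ of finite index, with a homomorphism to $\mathrm{Spin}(24,1)$ whose orbit map is a quasi-isometric embedding.

Let $S$ be the complex spin representation, of dimension $2^{12}$, with a Hermitian norm invariant under the stabilizer of $o$. A translation of length $\tau$ along a geodesic through $o$ acts on $S$ with eigenvalues $e^{\tau/2}$ and $e^{-\tau/2}$, each of multiplicity $2^{11}$. By the Cartan decomposition, any $g$ has singular values $e^{\pm d(o,go)/2}$ with these multiplicities. So $S$ is a half-expanding representation of $\Gamma'$.

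Let $V$ be the representation of $\Gamma^+$ induced from $S$, and put $N=\dim V$. Its restriction to $\Gamma'$ is a sum of copies of $S$ twisted by automorphisms of $\Gamma'$. Each summand is half-expanding, and therefore $V$ is half-expanding for $\Gamma^+$.

By the normal form theorem for free products, the subgroups $t^i\Gamma t^{-i}$ with $0\leq i<m$ generate an undistorted copy of $\Gamma_m$. The restriction of $V$ to $\Gamma_m$ is half-expanding. It takes values in $\SL(V)$ because $\Gamma_m$ is perfect. By Section~\ref{sec:anosov}, it is Anosov for the stabilizer of an $(N/2)$-plane.
\end{proof}

\subsection{Homology projective spaces}

For $r\geq1$, put $V_r=V\otimes\C^r$, $k=Nr/2$ and $n=2k-1$. The representation of $\Gamma_m$ on $V_r$ is half-expanding. Let $\Lambda\subset\PP(V_r)$ be its limit set \eqref{eq:limit}, let $\Omega$ be the complement, and define
\[ X_{m,r}=\Gamma_m\backslash\Omega. \]

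\begin{proof}[Proof of Theorem~\ref{thm:main}]
The group $\Gamma_m$ is classified by a wedge of $m$ copies of $L$. It is infinite, torsion-free, hyperbolic and acyclic. Theorem~\ref{thm:topology} gives (i) and (ii) for $X=X_{m,r}$.

The domain $\Omega$ is connected, since $\Lambda$ lies in a union of linear subspaces whose complement we now examine through homology. By Alexander duality, $H_1(\PP^n,\Omega)\simeq \check H^{2n-1}(\Lambda)$. The set $\Lambda$ is a $\PP^{k-1}$-bundle over $\partial\Gamma_m$, and $\dim\partial\Gamma_m\leq1$ by \cite{BM} because $\Gamma_m$ has a $2$-dimensional classifying space. So $\dim\Lambda\leq2k-1<2n-1$, and this group vanishes.

It follows that $\pi_1X$ surjects onto $\Gamma_m$. In particular it is infinite, and by Grushko's theorem it needs at least $m$ generators. For fixed $r$, the manifolds $X_{m,r}$ therefore have infinitely many homotopy types.

Suppose that $X$ were K\"ahler. Its K\"ahler class would be a real multiple of $h$, and the multiple would be positive because $n$ is odd and $h^n=1$. Then $c_1(X)=(n+1)h$ would be positive. So $X$ would be Fano, hence simply connected, which is a contradiction.
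\end{proof}

\section{Complex geometry}\label{sec:complex}

We now use the second method of \cite{DS}, extension across a small limit set. Throughout, $X=X_{m,r}$ and $n\geq2C+5$. Put
\[ j=\frac{n-1}{2}-C\geq2. \]

\subsection{Size of the limit set}

\begin{lem}\label{lem:size}
The limit set $\Lambda$ lies in an algebraic subvariety $\Sigma\subset\PP^n$ of complex codimension at least $j+2$. In particular, its Hausdorff measure in dimension $2n-2j-2$ vanishes.
\end{lem}

\begin{proof}
The limit map of $V_r$ is $\xi\otimes\C^r$, where $\xi$ is the limit map of $V$. So $\Lambda$ lies in the union $\Sigma$ of the spaces $\PP(E\otimes\C^r)$ with $E\in\Gr_{N/2}(V)$. This is the image of a projective bundle of dimension $N^2/4+k-1$. Its codimension is at least $k-N^2/4=j+2$.
\end{proof}

\subsection{Cohomology of holomorphic bundles}

\begin{thm}[{Harvey \cite{Har}; see also \cite[Section~6]{DS}}]\label{thm:harvey}
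Let $A$ be a closed subset of an $n$-dimensional complex manifold $Y$, with vanishing Hausdorff measure in dimension $2n-2j-2$. For a holomorphic vector bundle $E$ on $Y$, restriction $H^q(Y,E)\to H^q(Y-A,E)$ is an isomorphism for $q\leq j$.
\end{thm}

(The statement for vector bundles follows from that for the trivial line bundle. Apply the latter to small Stein open sets and use the Leray spectral sequence of the inclusion $Y-A\to Y$.)

\begin{proof}[Proof of Theorem~\ref{thm:complex}]
The complement $\PP^n-\Sigma$ is simply connected by Lemma~\ref{lem:size}. It is obtained from the connected manifold $\Omega$ by removing a proper analytic subset, so its fundamental group surjects onto $\pi_1\Omega$. Thus $\Omega$ is simply connected, which gives (i).

Let $E$ be an $\SL(V_r)$-equivariant holomorphic bundle on $\PP^n$, with descent $E_X$. The covering $\Omega\to X$ gives a spectral sequence
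\[ E_2^{a,b}=H^a(\Gamma_m,H^b(\Omega,E))\Longrightarrow H^{a+b}(X,E_X). \]
By Lemma~\ref{lem:size} and Theorem~\ref{thm:harvey}, we may replace $\Omega$ by $\PP^n$ in the rows $b\leq j$.

First take $E$ to be the bundle of holomorphic $p$-forms. The group acts trivially on $H^b(\PP^n,E)$, so acyclicity gives $E_2^{a,b}=0$ for $a>0$ and $b\leq j$. Hence $h^{p,q}(X)=h^{p,q}(\PP^n)$ for $q\leq j$. Serre duality gives the same equality for $q\geq n-j$. This proves (ii).

In particular, $H^1(X,\OO)=H^2(X,\OO)=0$. The exponential sequence then identifies $\mathrm{Pic}(X)$ with $H^2(X,\Z)=\Z h$. By Proposition~\ref{prop:top}, the descent $H$ of $\OO(1)$ has first Chern class $h$. The Riemann-Roch theorem and Theorem~\ref{thm:main} give $\chi(X,H^d)=\chi(\PP^n,\OO(d))$. This proves (iii).

Finally take $E=\OO(1)$. The spectral sequence gives
\[ H^q(X,H)\simeq H^q(\Gamma_m,V_r^*)\qquad\text{for } q\leq j. \]
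In a half-expanding representation, an element of infinite order has no eigenvalue of modulus one. So there are no invariant vectors, and $H^0(X,H)=0$. The group $\Gamma_m$ has a finite $2$-dimensional classifying complex of Euler characteristic one. The alternating sum of the dimensions of $H^q(\Gamma_m,V_r^*)$ for $0\leq q\leq2$ is therefore $\dim V_r=n+1$. This proves (iv).
\end{proof}

\section{Examples and complements}\label{sec:complements}

The same groups show that quadrics, too, are not determined by their cohomology rings and Chern classes.

\begin{cor}
For every positive $n\equiv-1\pmod N$, there is a compact complex manifold with infinite fundamental group that has the integral cohomology ring and the Chern classes of the smooth quadric of dimension $2n$.
\end{cor}

\begin{proof}
Write $n=Nr-1$. The representation of $\Gamma$ on $V_r\oplus V_r^*$ is half-expanding. Its limit subspaces have the form $E\oplus E^\perp$, where $E\in\Gr_k(V_r)$ and $E^\perp$ is the annihilator of $E$. Their projectivizations lie in the invariant quadric
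\[ Q=\{[v,\phi]:\phi(v)=0\}\subset\PP(V_r\oplus V_r^*). \]
The set $Q-\Lambda$ is closed and invariant in the domain of discontinuity, so $\Gamma$ acts on it freely, properly discontinuously and cocompactly.

The fibers of $\Lambda\to\partial\Gamma$ are $\SL(V_r)$-translates of a linear subspace $\PP^n\subset Q$. The cohomology of this subspace is generated by the restriction of the hyperplane class. Proposition~\ref{prop:top} therefore applies to $Y=Q$.

Finally, $\dim\Lambda\leq2n+1<4n-1$, so $Q-\Lambda$ is connected by Alexander duality. The fundamental group of the quotient thus surjects onto $\Gamma$.
\end{proof}

\begin{thebibliography}{KLP18b}
\small
\bibitem[Ago13]{Agol} I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. 18 (2013), 1045--1087.
\bibitem[BM91]{BM} M.~Bestvina and G.~Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991), 469--481.
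\bibitem[BPS19]{BPS} J.~Bochi, R.~Potrie and A.~Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. 21 (2019), 3343--3414.
\bibitem[Bou97]{Bou} M.~Bourdon, \emph{Sur la dimension de Hausdorff de l'ensemble limite d'une famille de sous-groupes convexes co-compacts}, C. R. Acad. Sci. Paris 325 (1997), 1097--1100.
\bibitem[BH99]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[Che26]{Chen} Z.~Chen, \emph{Conditional Oka complex structures of the six-sphere}, arXiv:2609.26706.
\bibitem[Deb15]{Deb} O.~Debarre, \emph{Cohomological characterizations of the complex projective space}, arXiv:1512.04321.
\bibitem[Dol72]{Dold} A.~Dold, \emph{Lectures on algebraic topology}, Springer, 1972.
\bibitem[DS20]{DS} D.~Dumas and A.~Sanders, \emph{Geometry of compact complex manifolds associated to generalized quasi-Fuchsian representations}, Geom. Topol. 24 (2020), 1615--1693.
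\bibitem[EM06]{EM} H.~Emerson and R.~Meyer, \emph{Euler characteristics and Gysin sequences for group actions on boundaries}, Math. Ann. 334 (2006), 853--904.
\bibitem[Fuj80]{Fuj} T.~Fujita, \emph{On topological characterizations of complex projective spaces and affine linear spaces}, Proc. Japan Acad. Ser. A 56 (1980), 231--234.
\bibitem[GW12]{GW} O.~Guichard and A.~Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012), 357--438.
\bibitem[Hag06]{Hag} F.~Haglund, \emph{Commensurability and separability of quasiconvex subgroups}, Algebr. Geom. Topol. 6 (2006), 949--1024.
\bibitem[HW08]{HW} F.~Haglund and D.~Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.
\bibitem[Har74]{Har} R.~Harvey, \emph{Removable singularities of cohomology classes in several complex variables}, Amer. J. Math. 96 (1974), 498--504.
\bibitem[HK57]{HK} F.~Hirzebruch and K.~Kodaira, \emph{On the complex projective spaces}, J. Math. Pures Appl. 36 (1957), 201--216.
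\bibitem[Kap05]{Kap} M.~Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol. 9 (2005), 1915--1951.
\bibitem[KLP18a]{KLP1} M.~Kapovich, B.~Leeb and J.~Porti, \emph{Dynamics on flag manifolds: domains of proper discontinuity and cocompactness}, Geom. Topol. 22 (2018), 157--234.
\bibitem[KLP18b]{KLP2} M.~Kapovich, B.~Leeb and J.~Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings}, Geom. Topol. 22 (2018), 3827--3923.
\bibitem[L\'ar98]{Lar} F.~L\'arusson, \emph{Compact quotients of large domains in complex projective space}, Ann. Inst. Fourier 48 (1998), 223--246.
\bibitem[LW90]{LW} A.~Libgober and J.~Wood, \emph{Uniqueness of the complex structure on K\"ahler manifolds of certain homotopy types}, J. Differential Geom. 32 (1990), 139--154.
\bibitem[Mas88]{Mas} B.~Maskit, \emph{Kleinian groups}, Springer, 1988.
\bibitem[Nor86]{Nori} M.~Nori, \emph{The Schottky groups in higher dimensions}, Contemp. Math. 58 (1986), 195--197.
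\bibitem[PY07]{PY} G.~Prasad and S.-K.~Yeung, \emph{Fake projective planes}, Invent. Math. 168 (2007), 321--370.
\bibitem[SV02]{SV} J.~Seade and A.~Verjovsky, \emph{Higher dimensional complex Kleinian groups}, Math. Ann. 322 (2002), 279--300.
\bibitem[Yau77]{Yau} S.-T.~Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. U.S.A. 74 (1977), 1798--1799.
\end{thebibliography}

\end{document}
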